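\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Unlikely Intersections with Newton Strata and Central Leaves}
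\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\cX$ be an integral model of a Shimura variety of abelian type with simple adjoint group, such as $\mathcal{A}_g$. We show that a subvariety of bounded degree in the reduction of $\cX$ modulo a large prime meets every Newton stratum, Ekedahl--Oort stratum and central leaf in the expected dimension, apart from isolated points and from components lying in a fixed finite union of proper special subvarieties. Results of this kind were known for Bruhat strata and for certain supersingular loci. Our theorem applies to any condition on the crystal that can be written with boundedly many equations, and it extends to smooth projective families with arbitrary Hodge numbers. It follows that, away from special loci and finitely many primes, supersingular curves of a fixed genus $g \geq 9$ and supersingular quintic surfaces do not move in families. We also show that isolated points have to be excluded.
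\end{abstract}

\tableofcontents

\section{Introduction}

Functional transcendence theory explains unexpectedly large intersections between algebraic conditions and conditions on periods. Its central results, the Ax--Schanuel theorems of \cite{MPT,BT,BCFN}, belong to characteristic zero. Urbanik \cite{UrbCycles} showed that they also constrain the reductions of a family at all large primes, since a formal period map makes sense to high order when $p$ is large. In \cite{UrbBruhat} he applied this to Bruhat strata, which record the relative position of the Hodge and conjugate filtrations. He proved that the positive-dimensional unlikely intersections of a fixed subvariety with these strata are confined to special subvarieties. Urbanik and Yang \cite{UY} have since proved theorems of the same kind for several supersingular loci.

The argument for Bruhat strata rests on a local model. The conjugate filtration is horizontal, so the period map sends a stratum into a Schubert variety. Newton strata and central leaves depend on Frobenius modulo higher powers of $p$, their equations have degree growing with $p$, and no comparable model is apparent. In this paper we show that a model is not needed. It is enough that a stratum can be described by a bounded number of equations in Witt vectors and their Frobenius images.

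Throughout, $R = \mathcal{O}_E[1/N] \subset \C$, where the number field $E$ and the integer $N$ are large enough for the data at hand to spread out. The letter $k$ denotes an algebraically closed field of characteristic $p > 0$ with a map $R \to k$. We write $W = W(k)$ and $W_m = W/p^m$, and $\sigma$ is the Frobenius. The degree of a quasi-projective variety is the degree of its closure.

\subsection{The Shimura Setting}

Let $\cX \subset \mathbb{P}^M_R$ be the integral canonical model of a connected Shimura variety of abelian type and neat level, with group $G$. The fibre $\cX_k$ is partitioned into Bruhat strata, into Ekedahl--Oort strata, into Newton strata and into central leaves; see \cite{SZ} and \cite[\S3]{UrbBruhat}. For the moduli space $\mathcal{A}_{g,n}$ of principally polarized abelian varieties with level $n \geq 3$, these record respectively the $a$-number, the $p$-torsion, the $p$-divisible group up to isogeny, and the polarized $p$-divisible group itself. A \emph{standard stratum} is any non-empty intersection of loci of these four kinds.

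The tangent bundle of $\cX$ is a direct sum indexed by the $\Q$-simple factors of $G^{\mathrm{ad}}$. We call an irreducible $Z \subset \cX_k$ \emph{moving} if the tangent bundle of its smooth locus has non-zero projection to each summand. When $G^{\mathrm{ad}}$ is $\Q$-simple, as for $\mathcal{A}_{g,n}$, this just says that $\dim Z > 0$.

\begin{thm}\label{shimura}
For every $D \geq 1$ there is a closed subscheme $\cZ \subset \cX$, each of whose complex components lies in a proper special subvariety, with the following property. For any $k$, let $T \subset \cX_k$ be an irreducible subvariety of degree at most $D$, and let $\Sigma \subset \cX_k$ be a standard stratum. Then every moving component $Z$ of $T \cap \Sigma$ that is not contained in $\cZ_k$ satisfies
\[ \dim Z \leq \dim T + \dim \Sigma - \dim \cX_k . \]
\end{thm}

The scheme $\cZ$ is allowed to contain finitely many fibres of $\cX \to \Spec R$. Since $\cX_k$ is smooth, equality holds whenever $\Sigma$ is equidimensional, which is the case for each of the four kinds of strata. Taking for $\Sigma$ a Bruhat stratum, and for $T$ the components of the fibres of a fixed $R$-scheme, one recovers \cite[Thms. 1.2, 1.3]{UrbBruhat}. Supersingular strata of given Artin invariant in orthogonal Shimura varieties were treated in \cite[Thm. 1.7]{UY}. Note that our $T$ need not lift to characteristic zero, and that $\cZ$ depends only on the degree bound.

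The Torelli locus is Hodge generic, so its closure $\mathcal{T}_g \subset \mathcal{A}_{g,n}$ is not contained in $\cZ$. The supersingular locus has dimension $\lfloor g^2/4 \rfloor$ by \cite{LO}. We therefore obtain the following.

\begin{cor}\label{torelli}
For $g \geq 2$ there is a dense open subscheme $\mathcal{U} \subset \mathcal{T}_g$, whose complement over $\C$ lies in finitely many proper special subvarieties, with the following property. If $\Sigma \subset \mathcal{A}_{g,n,k}$ is a Newton stratum, Ekedahl--Oort stratum or central leaf of codimension $c$, then every component of $\mathcal{U}_k \cap \Sigma$ has dimension $\max(0, 3g-3-c)$. In particular, for $g \geq 9$ each $\mathcal{U}_k$ has only finitely many supersingular points.
\end{cor}

The last assertion was proved for $g \geq 16$ in \cite[Thm. 1.6]{UY}, in response to a question of Oort. The bound $9$ is the natural one, because for $2 \leq g \leq 8$ every component of the supersingular locus of $\mathcal{T}_{g,k}$ has positive dimension.

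One may ask whether Theorem \ref{shimura} also holds for isolated points when $T$ comes from a fixed variety in characteristic zero. It does not, even for Bruhat strata.

\begin{prop}\label{isolated}
For $g \geq 3$ there is a Hodge generic irreducible hypersurface in $\mathcal{A}_{g,n,\Qbar}$ such that the superspecial points of its reductions are Zariski dense in an integral model of it.
\end{prop}

The expected dimension here is $-1$. Taking the product with a modular curve shows also that ``moving'' cannot be weakened to ``positive-dimensional'' for non-simple groups.

\subsection{The Hodge-Theoretic Setting}\label{hodgeintro}

Let $f : X \to S$ be a smooth projective family over $R$, where $S \subset \mathbb{P}^M_R$ is smooth and locally closed and $S_\C$ is connected. Fix a degree $w$, and consider:
\begin{itemize}
\item[-] the variation of Hodge structure $\mathbb{V} = R^w f_* \Q$, a fibre $V$ of it, and its connected algebraic monodromy group $\bH \subset \GL(V)$, which we assume to be non-trivial;
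\item[-] the de Rham bundle $\mathcal{H}$, with Hodge filtration $F^\bullet$ and connection $\nabla$;
\item[-] a finite set $\tau$ of global Hodge tensors, each a section of some $\mathbb{V}^{\otimes a} \otimes (\mathbb{V}^*)^{\otimes a}$, and its stabilizer $G \subset \GL(V)$, with Lie algebra $\fg$.
\end{itemize}
We make two assumptions.
\begin{itemize}
\item[] (Crys) The de Rham realizations $\tau_{\mathrm{dR}}$ are defined over $R$, and are fixed by the crystalline Frobenius at every prime of $R$.
\item[] (Mon) The group $G^\circ$ is reductive with derived group $\bH$, and $G$ normalizes each of the $\Q$-simple factors $\bH_1, \dots, \bH_r$ of $\bH$.
\end{itemize}
Classes of algebraic cycles satisfy (Crys), and Shimura varieties of Hodge type satisfy both conditions. The technical result \cite[Thm. 1.8]{UrbBruhat} on Bruhat loci assumes less about the tensors, but (Crys) is needed even to define the finer strata.

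Let $\mu$ be the Hodge cocharacter of $G$. In a suitable basis, the Frobenius on the crystalline cohomology at a point $s \in S(k)$ has the form $v \mapsto g\,\sigma(\mu(p) v)$ with $g \in G(W)$; see \S\ref{frames}. We call $g$ a \emph{Frobenius matrix} at $s$. Say that $g, g' \in G(W)$ are \emph{equivalent} if $g\,\sigma(\mu(p))$ and $g'\sigma(\mu(p))$ are $\sigma$-conjugate under $G(W)$. Any two Frobenius matrices at $s$ are equivalent. Using Witt coordinates, we regard $G(W_m)$ as a smooth $k$-variety of dimension $m \dim G$.

\begin{defn}\label{stratum}
A \emph{stratum of complexity at most $D$} is a locally closed subset $\Sigma \subset G(W_m)$, with $m \leq D$, such that:
\begin{itemize}
\item[(i)] the preimage of $\Sigma$ in $G(W)$ is a union of equivalence classes;
\item[(ii)] $\Sigma$ is open in a set of the form
\[ \Sigma' = \{ g \in G(W_m) : \mathbf{f}(g, y, \sigma g, \sigma y) = 0 \text{ for some } y \in W_m^D \}, \]
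where $\mathbf{f}$ is a system of at most $D$ polynomials over $W_m$ of degree at most $D$.
\end{itemize}
We put $\codim \Sigma = m \dim G - \dim \Sigma$. We write $S_\Sigma \subset S_k$ for the locus of points whose Frobenius matrices reduce into $\Sigma$.
\end{defn}

All the standard strata have complexity bounded independently of $p$ (Lemma \ref{standard}). The differential $\theta$ of the period map has components $\theta_1, \dots, \theta_r$, one for each factor of $\bH$. An irreducible subvariety of $S_k$ is \emph{moving} if no $\theta_j$ vanishes identically on the tangent bundle of its smooth locus.

\begin{thm}\label{main}
Assume \emph{(Crys)} and \emph{(Mon)}, and fix $D \geq 1$. There is a closed subscheme $\cZ \subset S$, none of whose complex components is Hodge generic, with the following property. For any $k$, let $T \subset S_k$ be an irreducible subvariety of degree at most $D$, and let $\Sigma$ be a stratum of complexity at most $D$. Then every moving irreducible $Z \subset T \cap S_\Sigma$ that is not contained in $\cZ_k$ satisfies
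\[ \dim Z \leq \dim T - \codim \Sigma . \]
If $\bH$ is $\Q$-simple and the period map is quasi-finite, then ``moving'' may be replaced by ``positive-dimensional''.
\end{thm}

The bound is an equality when $\Sigma$ is equidimensional and $Z$ is a component of $T \cap S_\Sigma$. There is no restriction on the Hodge numbers. As an illustration, call a surface over $k$ supersingular if its second crystalline cohomology has the single slope $1$.

\begin{cor}\label{quintic}
Let $S \subset \mathbb{P}^{55}_R$ be the space of smooth quintic surfaces in $\mathbb{P}^3$. There is a closed subscheme $\cZ \subset S$, with no Hodge generic complex component, such that for every $k$ the supersingular quintics in $S_k \setminus \cZ_k$ fall into finitely many isomorphism classes.
\end{cor}

De Jong asked whether families of supersingular quintics exist for infinitely many $p$. The corollary was proved in \cite[Thm. 1.9]{UY} for those surfaces whose Tate classes generate the crystalline cohomology up to a cokernel killed by $p$.

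The strategy of combining Ax--Schanuel with a compactness argument over the primes is Urbanik's. We implement it with ultraproducts of Frobenius maps, in the spirit of \cite{Hru,BMS}, although we use none of the theorems of those papers. Along a curve in $S_\Sigma$, the Frobenius matrix modulo $p$ solves the Gauss--Manin equation up to a logarithm. Ax--Schanuel then supplies many derivations that move this matrix while fixing all $p$-th powers (\S\ref{transsec}). The main new step turns these derivations into deformations inside $\Sigma$ (\S\ref{wittsec}), so that $\Sigma$ cannot be too small.

\begin{rem}
We do not prove that intersections of non-negative expected dimension are non-empty, and we give no explicit bound for the excluded primes.
\end{rem}

\section{A Criterion for Intersections with Strata}

\subsection{Additional Setup}

\subsubsection{Frames and Frobenius Matrices}\label{frames}

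We keep the notation of \S\ref{hodgeintro}. By spreading out, we may assume the following. Every residue characteristic of $R$ is unramified in $E$, and exceeds both $\dim V$ and $\dim(X/S)+1$. The Hodge cohomology sheaves of $f$ are locally free. The group $G$ is a smooth closed subgroup scheme of $\GL(V)$ over $\Z[1/N]$, and $\fg = \mathfrak{z} \oplus \bigoplus_j \mathfrak{h}_j$, where $\mathfrak{z}$ is the centre and $\mathfrak{h}_j = \operatorname{Lie} \bH_j$. The cocharacter $\mu$ is defined over $R$. Finally, $S$ is covered by finitely many affine \'etale charts $S'$ with \emph{adapted frames}. These are isomorphisms $V \otimes \mathcal{O}_{S'} \simeq \mathcal{H}_{S'}$ that carry $\tau$ to $\tau_{\mathrm{dR}}$ and the filtration by weights of $\mu$ to $F^\bullet$.

Write $\fg^j$ for the weight $j$ part of $\fg$, and put $F^j \fg = \bigoplus_{j' \geq j} \fg^{j'}$. In an adapted frame $\nabla = d + A$. By Griffiths transversality the form $A$ takes values in $F^{-1}\fg$. Its $\fg^{-1}$-component is $\theta$, and $\theta_j$ is the $\mathfrak{h}_j$-component of $\theta$.

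Lift a point of $S'(k)$ to $S'(W)$. The cohomology $M$ of the lifted variety is strongly divisible, that is, $\sum_j p^{-j} \Phi(F^j M) = M$, where $\Phi$ is the crystalline Frobenius \cite{Maz,FM}. So in the adapted frame $\Phi$ has matrix $g\,\sigma(\mu(p))$ with $g \in \GL(V_W)$, and $g \in G(W)$ by (Crys). This defines Frobenius matrices.

The same construction applies over the Witt vectors of the perfection of $\mathcal{O}(S'_k)$. It gives a morphism from the perfection of $S'_k$ to $G(W_m)$. Thus $S_\Sigma$ is locally closed. As $G(W_m)$ is smooth, we also get
\begin{equation}\label{lower}
\dim_s (T \cap S_\Sigma) \geq \dim T - c
\end{equation}
whenever a Frobenius matrix at $s \in T$ lies on a component of $\Sigma$ of codimension $c$.

We next describe the equivalence classes. For $h \in G(W)$ put $h^\flat = \mu(p) h \mu(p)^{-1}$. The class of $g$ consists of the elements $h\, g\, \sigma(h^\flat)^{-1}$ with $h, h^\flat \in G(W)$. Let $P \subset G$ be the stabilizer of the filtration, and let $\mathfrak{u} = \bigoplus_{j<0} \fg^j$. If $h^\flat$ is integral then $h \bmod p$ lies in $P(k)$, so $h$ lies in the open cell $\exp(\mathfrak{u}) P$. Hence the pairs $(h, h^\flat)$ are parametrized by the $W$-points of the smooth scheme $\mathcal{K} = \mathfrak{u} \times P$, through the morphisms
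\begin{equation}\label{param}
h(u,q) = \exp(\mu(p)^{-1} u \mu(p))\, q, \qquad h^\flat(u,q) = \exp(u)\, \mu(p) q \mu(p)^{-1}.
\end{equation}
Both are given by polynomials over $W$ of bounded degree. The differential of $h$ at $(0,1)$ has image
\begin{equation}\label{lie}
\mathfrak{k} = \bigoplus_j p^{\max(0,-j)} \fg^j_W \ \supset\ F^0 \fg_W + p F^{-1} \fg_W .
\end{equation}

\subsubsection{Stratifications}

The following is a version of Vasiu's crystalline boundedness principle \cite{Vas}. We include a proof because we need the bound to be independent of $p$.

\begin{lem}\label{bounded}
Let $d = \dim G$ and $m_0 = w(2d+1)+1$. Elements of $G(W)$ that are congruent modulo $p^{m_0}$ are equivalent.
\end{lem}

\begin{proof}
Let $b = g\,\sigma(\mu(p))$ and $\phi(x) = b\,\sigma(x) b^{-1}$, so that $p^w \phi$ preserves $\operatorname{End}(V_W)$. We first show that $\fg_W \subset (1-\phi)\, p^{-wd} \fg_W$. Given $\xi \in \fg_W$, choose a relation $\sum_{i=0}^d a_i \phi^i \xi = 0$ with $a_i \in W$ not all divisible by $p$. The map $\lambda \mapsto \sum_i \sigma^{-i}(\lambda a_i)$ on $W$ is $\Z_p$-linear and surjective modulo $p$, so it takes the value $1$ at some $\lambda$. Modulo $(1-\phi)\, p^{-wd}\fg_W$ we have $\lambda a_i \phi^i \xi \equiv \sigma^{-i}(\lambda a_i) \xi$. Summing over $i$ gives $0 \equiv \xi$, as claimed.

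Now let $\gamma \in G(W)$ satisfy $\gamma \equiv 1 + p^j \xi \pmod{p^{2j}}$ with $j \geq m_0$ and $\xi \in \fg_W$. Choose $y \in p^{j-wd}\fg_W$ with $y - \phi y = p^j \xi$, and choose $h \in G(W)$ with $h \equiv 1 + y \pmod{p^{2(j-wd)}}$. Then $h^{-1} \gamma b\, \sigma(h) = \gamma' b$, where $\gamma' = h^{-1}\gamma\, \phi(h)$ is congruent to $1$ modulo $p^{2(j-wd)-w}$. This exponent is greater than $j$. Iterating and passing to the limit shows that $\gamma b$ is $\sigma$-conjugate to $b$ under $G(W)$.
\end{proof}

\begin{lem}\label{standard}
The following sets, and their intersections, are strata of complexity bounded independently of $k$:
\begin{itemize}
\item[(a)] the double cosets $P(k) g\, \sigma(P^{\mathrm{opp}})(k) \subset G(k)$ (Bruhat strata);
\item[(b)] the images of equivalence classes in $G(k)$ (Ekedahl--Oort strata);
\item[(c)] the images of equivalence classes in $G(W_{m_0})$ (central leaves);
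\item[(d)] the loci where $g\,\sigma(\mu(p))$ has a given Newton polygon on $V$, and, for connected $G$, the loci $\Sigma_b$ where it lies in a given $\sigma$-conjugacy class $[b]$ of $G(W[1/p])$ (Newton strata).
\end{itemize}
\end{lem}

\begin{proof}
Condition (i) of Definition \ref{stratum} is clear in each case. The sets in (a), (b) and (c) are orbits of algebraic groups, so they are locally closed. They have the form required in (ii), with the coordinates of the acting element as the variables $y$; for (b) and (c) use \eqref{param}.

By Lemma \ref{bounded}, the conditions in (d) depend only on $g \bmod p^{m_0}$. The Newton polygon lies on or above a given polygon if and only if, for each $i$, the slopes of $\bigwedge^i \Phi$ are at least a certain $\lambda_i$. Katz's basic slope estimate \cite[\S1.4]{KatzSlope} says that if an $F$-crystal of rank $\rho$ has all slopes at least $\lambda$, then its $(e+\rho)$-th iterate is divisible by $p^{\lceil e\lambda \rceil}$ for all $e \geq 1$. Conversely, this divisibility for a single $e$ forces all slopes to be at least $e\lambda/(e+\rho)$. The possible slopes form a finite set depending only on $\dim V$ and $w$, so a single bounded $e$ suffices. Lying on or above a polygon is therefore expressed by boundedly many congruences in $g, \sigma g, \sigma^2 g, \dots$ of bounded degree, modulo a bounded power of $p$. Introducing variables for the $\sigma^j g$ puts these in the form (ii). The locus with a given polygon is open in this closed set.

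For connected $G$, the Newton point decreases in the dominance order under specialization, and the Kottwitz invariant is constant \cite[Thm. 3.6]{RR}. A strict decrease lowers the sum of the squares of the slopes on $V$. So each of the finitely many $\Sigma_b$ is open and closed in the locus with its polygon.

Finally, a stratum pulls back to a higher level $m'$ on multiplying its equations by $p^{m'-m}$. A non-empty intersection involves at most one set of each kind.
\end{proof}

\subsection{Derivations and Functional Transcendence}\label{transsec}

We use the Ax--Schanuel theorem in the following form, which is \cite[Thm. A]{BCFN} for semisimple groups.

\begin{thm}\label{AS}
Let $Y$ be a smooth connected complex variety and $\Gamma$ a connected semisimple group. Consider a flat algebraic principal connection on $Y \times \Gamma$ with Zariski dense monodromy. Let $\mathcal{L}$ be a connected analytic submanifold of a horizontal leaf, whose projection to $Y$ is Zariski dense. Then the Zariski closure of $\mathcal{L}$ has dimension at least $\dim \mathcal{L} + \dim \Gamma$.
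\end{thm}

For an irreducible $Y \subset S_\C$, write $\bH_Y$ for the connected algebraic monodromy group of $\mathbb{V}$ on the smooth locus of $Y$.

\begin{lem}\label{monodromy}
Let $Y_0 \subset S_{\Qbar}$ be irreducible and Hodge generic. Let $Y \subset Y_{0,\C}$ be irreducible, and suppose that it contains a point mapping to the generic point of $Y_0$. If no $\theta_j$ vanishes identically on $Y$, then $\bH_Y = \bH$.
\end{lem}

\begin{proof}
We can write $Y$ as the fibre, at a $\Qbar$-generic point, of an irreducible family $\mathcal{Y} \to B$ of subvarieties of $Y_0$ defined over $\Qbar$. The map $\mathcal{Y} \to Y_0$ is dominant. After passing to dense open subsets defined over $\Qbar$, the variety $\mathcal{Y}$ is smooth, it maps to $Y_0^{\mathrm{sm}}$, and $\mathcal{Y} \to B$ is a topological fibration. The fundamental group of the fibre has normal image in $\pi_1(\mathcal{Y})$, and the latter has image of finite index in $\pi_1(Y_0^{\mathrm{sm}})$. So $\bH_Y$ is normal in $\bH_{Y_0}$. By Andr\'e's theorem \cite{And}, $\bH_{Y_0}$ is normal in the generic Mumford--Tate group, and hence in $\bH$. Both groups are defined over $\Q$, so $\bH_Y$ is a product of some of the $\bH_j$.

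If $\bH_j$ were omitted, the subvariation of $\operatorname{End}\mathbb{V}$ with fibre $\mathfrak{h}_j$ would have finite monodromy on $Y$. By the theorem of the fixed part it would be constant on a finite cover, and $\theta_j$ would vanish on $Y$.
\end{proof}

Let $(L, \partial)$ be an algebraically closed differential field with constant field $L_0 \supset E$. For $\eta \in S'(L)$ and $\delta \in \Der(L/L_0)$, we write $\delta\eta$ for the resulting tangent vector at $\eta$.

\begin{prop}\label{transcendence}
Let $\eta \in S'(L)$ and $\gamma \in G(L)$ satisfy $\partial \gamma = -A(\partial\eta)\gamma$. Suppose that the Zariski closure of $\eta$ in $S_E$ has a Hodge generic complex component, and that $\theta_j(\partial\eta) \neq 0$ for all $j$. Suppose that $L_0(\eta)$ has transcendence degree at most $n$ over $L_0$. Then the space $\ft = \{ \delta(\gamma)\gamma^{-1} : \delta \in \Der(L/L_0) \} \subset \fg_L$ satisfies
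\[ \ft + F^{-1}\fg_L = \fg_L \qquad \text{and} \qquad \dim_L \fg_L / (\ft + F^0 \fg_L) \leq n-1 . \]
\end{prop}

\begin{proof}
After multiplying $\gamma$ on the right by a constant, we may assume that $\gamma \in G^\circ(L)$. Let $\Gamma$ be the adjoint group of $G^\circ$, and let $\Xi \subset S' \times \Gamma$ be the Zariski closure of $(\eta, \gamma)$ over $L_0$. Consider the connection form $\omega = dg\, g^{-1} + A$, with values in $\fg/\mathfrak{z}$. We claim that $\omega$ is surjective on the tangent space at the generic point of $\Xi$.

Descend $\Xi$ to a countable algebraically closed field $L_1 \subset L_0$ containing $E$. Choose an $E$-embedding $L_1 \subset \C$ for which the closure $Y_0$ of $\eta$ in $S_{\Qbar}$ is Hodge generic. On a smooth dense open subset of $\Xi_\C$ the form $\omega$ has constant rank. Its kernel is integrable because $\nabla$ is flat. At the generic point the kernel contains the vector defined by $\partial$, so no $\theta_j$ vanishes on it.

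Let $\mathcal{L}$ be a local leaf of the kernel through a complex point that is generic over $L_1$. Let $Y$ be the smooth locus of the Zariski closure of its projection to $S'_\C$. Lemma \ref{monodromy} applies to the closure of the image of $Y$ in $S_\C$, so the monodromy on $Y$ is Zariski dense in $\Gamma$. Applying Theorem \ref{AS} to the part of $\mathcal{L}$ over $Y$ gives $\dim \Xi \geq \dim \mathcal{L} + \dim \Gamma$. Thus $\omega$ has rank at least $\dim \Gamma$, which proves the claim.

The tangent vectors to $\Xi$ at $(\eta,\gamma)$ all come from $\Der(L/L_0)$. So the claim gives $\ft + \mathfrak{a} + \mathfrak{z}_L = \fg_L$, where $\mathfrak{a} = \{ A(\delta\eta) : \delta \in \Der(L/L_0) \}$. We have $\mathfrak{z} \subset F^0\fg$ and $\mathfrak{a} \subset F^{-1}\fg_L$, which gives the first assertion. The second follows because $\dim \mathfrak{a} \leq n$ and $\ft \cap \mathfrak{a}$ contains the non-zero vector $A(\partial\eta)$.
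\end{proof}

\subsection{Equations in Witt Vectors}\label{wittsec}

We begin with an implicit function theorem. Let $\Omega$ be an algebraically closed field of characteristic $p$. If $\mathcal{V}$ is a smooth affine scheme over $W_m(\Omega)$ of relative dimension $v$, then its points over $W_m(\Omega)$ form a smooth $\Omega$-variety of dimension $mv$. Frobenius maps them to the points of the twist $\mathcal{V}^\sigma$.

\begin{lem}\label{implicit}
Let $\mathcal{C}$ and $\mathcal{V}$ be smooth affine schemes over $W_m(\Omega)$. Let $\alpha : \mathcal{C} \to \mathcal{V}$, $\beta : \mathcal{C} \to \mathcal{V}^\sigma$ and $\psi : \mathcal{C} \to \mathbb{A}^e$ be morphisms, with $\beta$ smooth. Put
\[ \mathcal{N} = \{ z \in \mathcal{C}(W_m(\Omega)) : \beta(z) = \sigma(\alpha(z)) \} . \]
Let $z_0 \in \mathcal{N}$, and let $\lambda$ be the length of the $W_m(\Omega)$-module $d\psi(\ker d\beta)$ at $z_0$. Then the image under $\psi$ of every neighbourhood of $z_0$ in $\mathcal{N}$ has dimension at least $\lambda$.
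\end{lem}

\begin{proof}
Choose \'etale coordinates $y_1, \dots, y_v$ on $\mathcal{V}^\sigma$ centred at $\beta(z_0)$. Pull them back along $\beta$, and complete them by $x_1, \dots, x_q$ to \'etale coordinates on $\mathcal{C}$ centred at $z_0$. By the theory of elementary divisors, after a linear change of the $x_j$ there are linear combinations $\psi_j$ of the components of $\psi - \psi(z_0)$ with
\[ \frac{\partial \psi_j}{\partial x_l}(z_0) = p^{a_j}\delta_{jl}, \qquad 0 \leq a_j \leq m, \qquad \lambda = \sum_{j=1}^q (m - a_j) . \]
Let $\mathcal{N}' \subset \mathcal{N}$ be the subset on which the last $a_j$ Witt components of each $x_j$ vanish. Near $z_0$ it is cut out by $mv + \sum a_j$ equations in a smooth variety of dimension $m(v+q)$. So it has dimension at least $\lambda$ at $z_0$. It suffices to prove that $z_0$ is isolated in its fibre under $\psi|_{\mathcal{N}'}$.

Suppose not. Then this fibre contains a non-constant arc through $z_0$. This gives a point $z \neq z_0$ with values in $W_m(\mathcal{O})$, where $\mathcal{O}$ is the perfection of a power series ring in one variable over $\Omega$. Expand each $x_j(z)$ and $y_j(z)$ as $\sum_l p^l [c_l]$. The digits $c_l$ lie in the maximal ideal of $\mathcal{O}$, and they are not all zero. Let $\varpi$ be one of least valuation, and put $I = [\varpi] W_m(\mathcal{O})$. An element lies in $I^j$ exactly when all its digits are divisible by $\varpi^j$.

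Since the coordinates are \'etale, $z \equiv z_0 \pmod I$. Hence $\beta(z) = \sigma(\alpha(z))$ is congruent to $\beta(z_0)$ modulo $\sigma(I) \subset I^2$. So $y_j(z) \in I^2$ for all $j$. Taylor's formula now gives
\[ 0 = \psi_j(z) \equiv p^{a_j} x_j(z) \pmod{I^2} . \]
Thus the first $m - a_j$ digits of $x_j(z)$ are divisible by $\varpi^2$, and the others vanish by the definition of $\mathcal{N}'$. Every digit is therefore divisible by $\varpi^2$, which contradicts the choice of $\varpi$.
\end{proof}

We now let the prime vary. Suppose that for each $i \geq 1$ we are given:
\begin{itemize}
\item[-] a field $k_i$ as above, of characteristic $p_i$, with $p_i \to \infty$;
\item[-] the separable closure $K_i$ of a function field over $k_i$, and its algebraic closure $\Omega_i$;
\item[-] a Cohen ring $C_i \supset W(k_i)$ of $K_i$, with a Frobenius lift $\sigma$ extending that of $W(k_i)$.
\end{itemize}
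The Frobenius lift determines a $\sigma$-equivariant embedding $C_i \subset W(K_i) \subset W(\Omega_i)$. Fix a non-principal ultrafilter on the indices; ``almost all'' will refer to it. The ultraproducts $k^* \subset K^*$ of the $k_i$ and the $K_i$ are fields of characteristic zero containing $E$. Frobenius induces an endomorphism $\sigma$ of $K^*$, which is bijective on $k^*$.

\begin{prop}\label{deform}
Fix $m$ and $D$. Let $\Sigma_i \subset G(W_m(k_i))$ be strata of complexity at most $D$, and let $g_i \in G(C_i)$ have image in $\Sigma_i(\Omega_i)$. Let $\bar g \in G(K^*)$ be the point defined by the reductions $g_i \bmod p_i$. For a field $L \supset K^*$, put
\[ \ft = \{ \delta(\bar g)\bar g^{-1} : \delta \in \Der(L/\sigma K^*) \} \subset \fg_L . \]
If $\ft + F^{-1}\fg_L = \fg_L$, then $\codim \Sigma_i \leq \dim_L \fg_L/(\ft + F^0\fg_L)$ for almost all $i$.
\end{prop}

\begin{proof}
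We work modulo $p_i^m$, and write $p$ for $p_i$ when $i$ is fixed. Let $\mathbf{f}_i$ and $\Sigma'_i$ be as in Definition \ref{stratum}.

\medskip\noindent\emph{Step 1: removing the quantifier.} In Witt coordinates, the condition $\mathbf{f}_i(g_i, y, \sigma g_i, \sigma y) = 0$ on $y$ is a system of at most $mD$ equations over $K_i$. Each has degree at most $Dp^m$, because the $l$-th Witt sum and product polynomials are isobaric of weight $p^l$ (in each factor, for the product). The system has a solution over $\Omega_i$. By B\'ezout's inequality, the reduced $K_i$-scheme it defines has a component of degree at most $(Dp^m)^{mD}$. Cutting with general hyperplanes over $K_i$, we find a solution $y_i$ over an extension of $K_i$ of degree at most $p^{j}$, where $j = (m+D)mD$. Since $K_i$ is separably closed, $\sigma^j y_i$ has entries in $W_m(K_i)$.

Next, $\sigma^{m-1} W_m(K_i) \subset C_i/p^m$. Indeed, an element of the left side is a sum of terms $p^l [x]^{p^{m-1-l}}$ with $x \in K_i$, and such a term is unchanged when $[x]$ is replaced by a lift of $x$ to $C_i$. So for $J = j+m-1$, which is independent of $i$, the tuple
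\[ a_i = (g_i, \sigma g_i, \dots, \sigma^J g_i, \sigma^J y_i) \]
has entries in $C_i/p^m$. Take the equations linking its first $J+1$ blocks, together with the twist of $\mathbf{f}_i$ by $\sigma^J$. They form a system $\mathbf{e}_i(a, \sigma a) = 0$ over $W_m(k_i)$, of bounded size and degree, which $a_i$ satisfies. If a solution over $W_m(\Omega_i)$ has its first block in $G$, then applying $\sigma^{-J}$ shows that this block lies in $\Sigma'_i(\Omega_i)$.

\medskip\noindent\emph{Step 2: a smooth model.} Let $W^* \subset C^*$ be the ultraproducts of the rings $W_m(k_i) \subset C_i/p_i^m$, and put $\pi = (p_i)_i$. These are Artinian local rings of length $m$, with maximal ideals generated by $\pi$. Their residue fields have characteristic zero, so there are compatible isomorphisms
\[ W^* \simeq k^*[\pi]/\pi^m, \qquad C^* \simeq K^*[\pi]/\pi^m . \]
We do not need them to respect $\sigma$. They show that every finite subset of $C^*$ lies in a smooth $W^*$-subalgebra $B$ with $B/\pi \to K^*$ injective. Namely, take $B = B_0[\pi]$ for a smooth $k^*$-subalgebra $B_0 \subset K^*$ containing the coefficients.

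Choose such a $B$ containing the entries of $a = (a_i)_i$ and the inverse of the determinant of its first block. Then choose such a $B'$ containing $B$ and $\sigma(B)$. Put $\mathcal{V} = \Spec B$ and $\mathcal{C} = \Spec B'$. Since $\sigma$ is injective on $C^*$ and bijective on $W^*$, we have $\Spec \sigma(B) = \mathcal{V}^\sigma$. The two inclusions give morphisms
\[ \alpha : \mathcal{C} \to \mathcal{V}, \qquad \beta : \mathcal{C} \to \mathcal{V}^\sigma . \]
Modulo $\pi$, the map $\beta$ is a dominant morphism of varieties in characteristic zero. Both schemes are flat over $W^*$, so after localizing $B'$ we may assume that $\beta$ is smooth.

The inclusion $B' \subset C^*$ is a point $z_0 \in \mathcal{C}(C^*)$ with $\beta(z_0) = \sigma(\alpha(z_0))$. We view $a$ as a morphism from $\mathcal{V}$ to affine space. The first block of $a \circ \alpha$ is a morphism $\psi : \mathcal{C} \to G$ with $\psi(z_0) = (g_i)_i$. Let $\mathbf{e} = (\mathbf{e}_i)_i$. Because $B'$ is a subring of $C^*$, the relation
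\begin{equation}\label{identity}
\mathbf{e}(a \circ \alpha,\ a^\sigma \circ \beta) = 0
\end{equation}
holds identically on $\mathcal{C}$.

Let $\ft^* \subset \fg_{K^*}$ be the reduction modulo $\pi$ of $d\psi(\ker d\beta)\psi(z_0)^{-1}$, taken at $z_0$. A derivation of $L$ over $\sigma K^*$ restricts to a derivation of $B'/\pi$ that kills $\sigma(B)/\pi$. Hence $\ft \subset \ft^* \otimes L$.

\medskip\noindent\emph{Step 3: counting dimensions.} The data of Step 2 are described by finitely many polynomial identities, including those which witness smoothness. For almost all $i$ they therefore give data $\mathcal{C}_i, \mathcal{V}_i, \alpha, \beta, \psi, z_0$ of the same kind over $W_m(k_i)$, satisfying \eqref{identity}. Ranks of matrices are also preserved. So the corresponding space $\ft_i \subset \fg_{K_i}$ satisfies
\begin{equation}\label{ranks}
\ft_i + F^{-1}\fg_{K_i} = \fg_{K_i}, \qquad \dim \fg_{K_i}/(\ft_i + F^0\fg_{K_i}) \leq \dim \fg_L/(\ft + F^0 \fg_L) .
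\end{equation}

Fix such an $i$ and extend scalars to $W_m(\Omega_i)$. If $\beta(z) = \sigma(\alpha(z))$, then $a(\alpha(z))$ solves the system of Step 1, by \eqref{identity}. So $\psi(z) \in \Sigma'_i$. As $\Sigma_i$ is open in $\Sigma'_i$, we have $\psi(z) \in \Sigma_i$ for such $z$ near $z_0$.

Now apply Lemma \ref{implicit} to the schemes $\mathcal{C}_i \times \mathcal{K} \times \mathcal{K}^\sigma$ and $\mathcal{V}_i \times \mathcal{K}$, with the maps that send $(z, \kappa, \kappa')$ to
\[ (\alpha(z), \kappa), \qquad (\beta(z), \kappa'), \qquad h(\kappa)\, \psi(z)\, (h^\flat)^\sigma(\kappa')^{-1} . \]
The base point is given by $z_0$ and the identity of $\mathcal{K}$. On the solution set we have $\kappa' = \sigma\kappa$. So by Definition \ref{stratum}(i), the third map sends a neighbourhood of the base point in the solution set into $\Sigma_i$. The lemma gives $\codim \Sigma_i \leq \operatorname{length} \mathcal{Q}$, where
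\[ \mathcal{Q} = \big(\fg \otimes W_m(\Omega_i)\big) \big/ \big(\mathfrak{k} + d\psi(\ker d\beta)\, g_i^{-1}\big) . \]
By the first part of \eqref{ranks} and Nakayama's lemma, $\mathcal{Q}$ is generated by the image of $F^{-1}\fg$. By \eqref{lie} it is then killed by $p$. Therefore $\mathcal{Q} = \fg_{\Omega_i}/(\ft_i \otimes \Omega_i + F^0\fg_{\Omega_i})$, and the second part of \eqref{ranks} finishes the proof.
\end{proof}

\subsection{The Criterion}

\begin{proof}[Proof of Theorem \ref{main}]
Call a moving irreducible $Z \subset S_k$ \emph{unlikely} if, for some $T$ and $\Sigma$ as in the theorem, $Z \subset T \cap S_\Sigma$ and $\dim Z > \dim T - \codim \Sigma$. Let $\cZ$ be the Zariski closure in $S$ of the images of all unlikely $Z$, for all $k$. Suppose that some complex component of $\cZ$ is Hodge generic, and let $\mathcal{F}$ be the irreducible component of $\cZ$ from which it comes. We will derive a contradiction.

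\medskip\noindent\emph{Step 1: a generic sequence of curves.} Let $Z$ be unlikely, and cut $Z$ and $T$ by $\dim Z - 1$ general hyperplanes. This preserves the degree bound and the difference of dimensions. We may arrange that the section of $Z$ passes through a general point in a general tangent direction, so that it has a moving component. Hence $\cZ$ is already the closure of the unlikely curves.

The scheme $\mathcal{F}$ has only countably many closed subsets. We can therefore choose unlikely curves $Z_i \subset \mathcal{F}_{k_i}$ such that each proper closed subset of $\mathcal{F}$ contains only finitely many of them. In particular $p_i \to \infty$. Let $T_i$ and $\Sigma_i$ be the associated subvarieties and strata. Passing to a subsequence, we may assume that $\dim T_i = n$, that the level $m$ of $\Sigma_i$ is constant, and that the generic points of the $Z_i$ lie in the image of a single chart $S'$. Unlikeliness says that
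\begin{equation}\label{contra}
\codim \Sigma_i \geq n \quad \text{for all } i .
\end{equation}

Let $K_i$ be the separable closure of $k_i(Z_i)$. Choose a separating variable $t$, put $\partial = d/dt$, and lift the generic point of $Z_i$ to $\eta_i \in S'(K_i)$. The ultraproduct $K^*$ inherits $t$ and $\partial$, and $\partial$ kills $\sigma K^*$. The point $\eta = (\eta_i)_i \in S'(K^*)$ maps to the generic point of $\mathcal{F}$, and $\theta_j(\partial \eta) \neq 0$ for all $j$. Any $n+1$ affine coordinates on $\mathbb{P}^M$ satisfy a non-trivial relation of degree at most $D$ on $T_i$. It follows that $k^*(\eta)$ has transcendence degree at most $n$ over $k^*$.

\medskip\noindent\emph{Step 2: the differential equation of Frobenius.} Let $C_i$ be the completed strict henselization of $W(k_i)[t]_{(p)}$, which is a Cohen ring of $K_i$. Lift $\eta_i$ to $\tilde\eta_i \in S'(C_i)$, and put $\tilde A = A(\partial\tilde\eta_i)$. For each integer $c$ with $0 \leq c \leq \dim G$, let $\sigma_c$ be the Frobenius lift on $C_i$ with $\sigma_c(t-c) = (t-c)^p$.

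With respect to $\sigma_c$, the crystalline Frobenius on $\tilde\eta_i^*\mathcal{H}$ has a matrix $b = g_{c,i}\,\sigma(\mu(p))$. Under the $\sigma_c$-equivariant embedding $C_i \subset W(\Omega_i)$, the matrix $g_{c,i}$ becomes a Frobenius matrix at the geometric generic point of $Z_i$. Since $C_i[1/p] \cap W(\Omega_i) = C_i$, we have $g_{c,i} \in G(C_i)$, and its image lies in $\Sigma_i(\Omega_i)$.

Frobenius is horizontal, so $\partial b + \tilde A b = p(t-c)^{p-1}\, b\, \sigma_c(\tilde A)$. Equivalently,
\[ \partial g_{c,i} + \tilde A g_{c,i} = (t-c)^{p-1}\, g_{c,i}\ \sigma_c\big( p\, \mu(p) \tilde A \mu(p)^{-1} \big) . \]
As $\tilde A \in F^{-1}\fg$, the last argument is integral, and it reduces to $\theta(\partial\eta_i)$ modulo $p$. This is the calculation behind Katz's formula for the $p$-curvature \cite{KatzCurv}. Reducing modulo $p_i$ and passing to the ultraproduct, we get $\bar g_c \in G(K^*)$ with
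\begin{equation}\label{ode}
\partial \bar g_c + A(\partial\eta)\bar g_c = \bar g_c\, \frac{\Theta_c}{t-c}, \qquad \Theta_c = \sigma\big( (t-c)\, \theta(\partial\eta) \big) .
\end{equation}
The matrix $\Theta_c$ is a nilpotent element of $\fg \otimes \sigma K^*$.

\medskip\noindent\emph{Step 3: removing the logarithm.} Adjoin indeterminates $\ell_c$ to $K^*$, and extend $\partial$ by $\partial \ell_c = 1/(t-c)$. Let $L$ be the algebraic closure of the resulting field, and let $L_0 \supset \sigma K^*$ be its field of constants. By \eqref{ode}, each of the elements
\[ \gamma_c = \bar g_c \exp(-\ell_c \Theta_c) \in G(L) \]
solves $\partial\gamma = -A(\partial\eta)\gamma$. So they differ by constant matrices, and they all generate the same field $L_0(\gamma_0)$. Its transcendence degree over $L_0$ is at most $\dim G$.

No non-trivial $L_0$-linear combination of the $1/(t-c)$ is a derivative in $L_0(t)$. By Ostrowski's theorem, the $\dim G + 1$ elements $\ell_c$ are therefore algebraically independent over $L_0$. We may thus fix $c$ such that $\ell_c$ is transcendental over $L_0(\gamma_c)$. Every $L_0$-derivation from $L_0(\gamma_c)$ to $L$ then extends to a derivation $\delta$ of $L$ with $\delta \ell_c = 0$, and for such $\delta$ we have
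\[ \delta(\bar g_c)\bar g_c^{-1} = \delta(\gamma_c)\gamma_c^{-1} . \]
So the space $\ft$ of Proposition \ref{deform}, formed with $\sigma_c$ and $\bar g_c$, contains the space $\ft$ of Proposition \ref{transcendence}, formed with $\eta$ and $\gamma_c$. Together the two propositions give $\codim \Sigma_i \leq n-1$ for almost all $i$. This contradicts \eqref{contra}.

\medskip
For the last assertion of the theorem, define $\cZ$ using all positive-dimensional $Z$ instead of the moving ones. If the period map is quasi-finite, then $\theta$ is injective on the relative tangent bundle of a dense open subscheme of $\mathcal{F}$ that is smooth over $R$. If moreover $r = 1$, it follows that all but finitely many of the curves $Z_i$ are moving. The same proof then applies.
\end{proof}

\section{Applications}

\subsection{Shimura Varieties}

\begin{proof}[Proof of Theorem \ref{shimura}]
Suppose first that $\cX$ is of Hodge type. Take $S = \cX$, take for $f$ the abelian scheme given by a symplectic embedding, and put $w = 1$. Let $\tau$ be a set of tensors defining $G$. Their de Rham realizations extend to the integral model and are fixed by Frobenius (\cite[Cor. 2.3.9]{Kis}; see \cite[\S1.1]{SZ}, and \cite{Lov} for models over $R$). So (Crys) holds. Condition (Mon) follows from the Borel density theorem. Since $\theta$ identifies the tangent bundle with $\fg^{-1}$, the two notions of moving subvariety agree.

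By definition, a standard stratum $\Sigma \subset \cX_k$ has the form $S_{\Sigma^\sharp}$ for one of the strata $\Sigma^\sharp$ of Lemma \ref{standard}. Put $c = \dim \cX_k - \dim \Sigma$. By \eqref{lower}, applied with $T$ a component of $\cX_k$, no Frobenius matrix of a point of $\cX_k$ lies on a component of $\Sigma^\sharp$ of codimension less than $c$. Remove all such components. What remains is open in $\Sigma^\sharp$. It still satisfies Definition \ref{stratum}(i), because it is defined by a condition on local dimensions. So it is a stratum of the same complexity, it has codimension at least $c$, and it still cuts out $\Sigma$. Theorem \ref{main} now gives the result, since a subvariety that is not Hodge generic lies in a proper special subvariety.

For abelian type we argue as in \cite[\S3]{UrbBruhat}. There is a finite \'etale surjection $\cX_1 \to \cX$ over $R$ from a connected Shimura variety of Hodge type with the same adjoint datum. By the construction of the strata in \cite[\S\S2--4]{SZ}, the preimage of a standard stratum is a finite union of standard strata. The components of the preimage of $T$ have degree bounded in terms of $D$. Dimensions and the property of being moving are preserved, and proper special subvarieties map to proper special subvarieties. So we may take for $\cZ$ the image of the subscheme already constructed in $\cX_1$.
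\end{proof}

\subsection{Quintic Surfaces}

For a connected unramified group, the intersection $[b] \cap G(W)\mu(p)G(W)$ has codimension
\begin{equation}\label{newtoncodim}
\langle \rho, \mu - \nu_b \rangle + \tfrac12 \operatorname{def}(b)
\end{equation}
in the double coset whenever it is non-empty. Here $\rho$ is the half-sum of the positive roots, $\nu_b$ is the Newton point, and $\operatorname{def}(b) \geq 0$ is the defect. See \cite[Part II]{He}, and \cite[Thm. 3.1]{Zhu} and \cite[\S4]{Tak} for mixed characteristic. The map $(h,g) \mapsto h\, g\, \sigma(\mu(p) h^{-1})$ is a fibration of $G(W)^2$ over the double coset of $\sigma(\mu(p))$, so \eqref{newtoncodim} is also the codimension of $\Sigma_b$. We use this formula only in the following proof.

\begin{proof}[Proof of Corollary \ref{quintic}]
Take $w = 2$. Let $\tau$ consist of the projector onto the hyperplane class and the tensor product of the cup product form with its dual. These are algebraic, and $G = \mathbb{G}_m \times \mathrm{O}_{52}$. We have $\bH = \mathrm{SO}_{52}$ by \cite{Bea}, so (Crys) and (Mon) hold.

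Let $\Sigma$ be the stratum where all slopes equal $1$. For $\gamma \in G(\Z_p)$, the operator $\gamma\sigma$ defines an unramified form of $G^\circ$, and the part of $\Sigma$ in the component $G^\circ\gamma$ is the basic stratum of that form. Since $h^{2,0} = 4$, formula \eqref{newtoncodim} gives
\[ \codim \Sigma \geq \langle \rho, \mu \rangle = 25+24+23+22 = 94 > 55 = \dim S_k . \]
By Theorem \ref{main} with $T = S_k$, every moving component of $S_\Sigma$ lies in $\cZ_k$.

By the infinitesimal Torelli theorem \cite{Gri}, the kernel of $\theta$ is the $15$-dimensional tangent space to the $\mathrm{PGL}_4$-orbit, once $N$ is large enough. So a component of $S_\Sigma$ that is not moving has dimension at most $15$. Being stable under $\mathrm{PGL}_4$, it is a single orbit.
\end{proof}

\subsection{Isolated Intersections}

\begin{proof}[Proof of Proposition \ref{isolated}]
Let $\phi$ be a non-constant rational function on the coarse moduli space $\mathcal{A}_{g,\Q}$, viewed as a meromorphic function on the Siegel upper half-space. It is real at the points $iY$ with $Y$ real and positive definite. Its radial derivative is not identically zero. Otherwise $\phi$ would be killed by a non-zero element of $\mathfrak{sp}_{2g}$ and by all its $\mathrm{Sp}_{2g}(\Z)$-conjugates, and these span the Lie algebra. So we can find $Y_0$ such that $\phi$ is holomorphic at $iY_0$ with non-zero radial derivative. After scaling $Y_0$ slightly, we may assume that $\phi(iY_0) \in \Q$.

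Let $T \subset \mathcal{A}_{g,n,\Qbar}$ be the irreducible hypersurface containing the image of the germ $\{\phi = \phi(iY_0)\}$ at $iY_0$. A proper totally geodesic submanifold of an irreducible symmetric space has real codimension at least the rank \cite{BO}, which here is $g \geq 3$. So $T$ is not special. Being a hypersurface, it is therefore Hodge generic.

The purely imaginary points of the germ form a maximal totally real submanifold of it, which is transverse to the real rays. The points $iyY$ with $y > 0$ real and $Y$ rational are dense in this submanifold. Hence their images are Zariski dense in $T$.

Let $x$ be the image of such a point. It lies on the special curve parametrized by $z \mapsto zY$, on which $\phi$ is not constant, so $x$ is defined over $\Qbar$. The corresponding abelian variety is isogenous to $\mathcal{E}^g$, where $\mathcal{E} = \C/(\Z + iy\Z)$. Thus $j(\mathcal{E})$ is a real algebraic number. By Elkies' theorem \cite{Elk}, an elliptic curve over a number field with a real embedding has infinitely many supersingular primes. At all but finitely many of these, the isogeny has degree prime to the residue characteristic, and so $x$ has superspecial reduction. The Zariski closure of the superspecial points therefore contains every such $x$, and hence contains $T$.
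\end{proof}

\begin{thebibliography}{BCFN21}

\bibitem[And92]{And}
Y.~Andr\'e. Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part. \emph{Compositio Math.}, 82:1--24, 1992.

\bibitem[BCFN21]{BCFN}
D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag and J.~Nagloo. A differential approach to Ax--Schanuel, I. arXiv:2102.03384.

\bibitem[Bea86]{Bea}
A.~Beauville. Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes. In \emph{Lecture Notes in Math.} 1194, pages 8--18. Springer, 1986.

\bibitem[BMS07]{BMS}
L.~B\'elair, A.~Macintyre and T.~Scanlon. Model theory of the Frobenius on the Witt vectors. \emph{Amer. J. Math.}, 129:665--721, 2007.

\bibitem[BO18]{BO}
J.~Berndt and C.~Olmos. On the index of symmetric spaces. \emph{J. reine angew. Math.}, 737:33--48, 2018.

\bibitem[BT19]{BT}
B.~Bakker and J.~Tsimerman. The Ax--Schanuel conjecture for variations of Hodge structures. \emph{Invent. Math.}, 217:77--94, 2019.

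\bibitem[Elk89]{Elk}
N.~Elkies. Supersingular primes for elliptic curves over real number fields. \emph{Compositio Math.}, 72:165--172, 1989.

\bibitem[FM87]{FM}
J.-M.~Fontaine and W.~Messing. $p$-adic periods and $p$-adic \'etale cohomology. \emph{Contemp. Math.}, 67:179--207, 1987.

\bibitem[Gri69]{Gri}
P.~Griffiths. On the periods of certain rational integrals, I, II. \emph{Ann. of Math.}, 90:460--541, 1969.

\bibitem[He16]{He}
X.~He. Hecke algebras and $p$-adic groups. In \emph{Current Developments in Mathematics 2015}. International Press, 2016.

\bibitem[Hru04]{Hru}
E.~Hrushovski. The elementary theory of the Frobenius automorphisms. arXiv:math/0406514.

\bibitem[Kat72]{KatzCurv}
N.~Katz. Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration). \emph{Invent. Math.}, 18:1--118, 1972.

\bibitem[Kat79]{KatzSlope}
N.~Katz. Slope filtration of $F$-crystals. \emph{Ast\'erisque}, 63:113--164, 1979.

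\bibitem[Kis10]{Kis}
M.~Kisin. Integral models for Shimura varieties of abelian type. \emph{J. Amer. Math. Soc.}, 23:967--1012, 2010.

\bibitem[LO98]{LO}
K.-Z.~Li and F.~Oort. \emph{Moduli of Supersingular Abelian Varieties}. Lecture Notes in Math. 1680. Springer, 1998.

\bibitem[Lov17]{Lov}
T.~Lovering. Integral canonical models for automorphic vector bundles of abelian type. \emph{Algebra Number Theory}, 11:1837--1890, 2017.

\bibitem[Maz73]{Maz}
B.~Mazur. Frobenius and the Hodge filtration (estimates). \emph{Ann. of Math.}, 98:58--95, 1973.

\bibitem[MPT19]{MPT}
N.~Mok, J.~Pila and J.~Tsimerman. Ax--Schanuel for Shimura varieties. \emph{Ann. of Math.}, 189:945--978, 2019.

\bibitem[RR96]{RR}
M.~Rapoport and M.~Richartz. On the classification and specialization of $F$-isocrystals with additional structure. \emph{Compositio Math.}, 103:153--181, 1996.

\bibitem[SZ17]{SZ}
X.~Shen and C.~Zhang. Stratifications in good reductions of Shimura varieties of abelian type. arXiv:1707.00439.

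\bibitem[Tak22]{Tak}
Y.~Takaya. Equidimensionality of affine Deligne--Lusztig varieties in mixed characteristic. arXiv:2212.13499.

\bibitem[Urb22a]{UrbCycles}
D.~Urbanik. Algebraic cycle loci at the integral level. Preprint, 2022.

\bibitem[Urb22b]{UrbBruhat}
D.~Urbanik. Unlikely intersections with Bruhat strata. Preprint, 2022.

\bibitem[UY26]{UY}
D.~Urbanik and Z.~Yang. Special loci in the moduli of curves. arXiv:2610.08382.

\bibitem[Vas06]{Vas}
A.~Vasiu. Crystalline boundedness principle. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 39:245--300, 2006.

\bibitem[Zhu17]{Zhu}
X.~Zhu. Affine Grassmannians and the geometric Satake in mixed characteristic. \emph{Ann. of Math.}, 185:403--492, 2017.

\end{thebibliography}

\end{document}
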